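# Resolution of singularities of vector fields in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every algebraic foliation by curves in characteristic zero has a smooth orbifold model on which all singularities have non-nilpotent linear part, that is, are log canonical. The modification is an isomorphism wherever the foliation already has this property. This was previously known in dimension at most three. The proof rests on a finite generation theorem for differential graded algebras of rational functions, which we obtain from the non-archimedean radius of convergence of the flow.

## 1. Introduction

Let $X$ be a smooth variety over a field $k$ of characteristic zero. A *foliation by curves* $\mathcal F$ is a saturated invertible subsheaf $T_{\mathcal F}\subset T_X$. A vector field is *elementary* at a closed point $x$ if it does not vanish at $x$, or if its linear part, acting on $\mathfrak m_x/\mathfrak m_x^2$, is not nilpotent. A foliation is elementary if its local generators are. This is equivalent to being log canonical [MP, Fact I.ii.4]. The resolution problem asks for a birational model on which $\mathcal F$ is everywhere elementary.

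**Previous results.** Seidenberg [Se] solved the problem in dimension two. In dimension three it was solved by Panazzolo [Pa] for real analytic fields and by McQuillan and Panazzolo [MP] in the complex and algebraic settings; see also Cano, Roche and Spivakovsky [CRS]. From dimension three on, orbifolds cannot be avoided [MP].

The weighted methods of [Pa, MP] led to the resolution algorithm for varieties in [Mc1], found independently in [ATW]. McQuillan [Mc1] names vector fields as a harder problem to which such methods should apply. In higher dimension, resolution is known for special classes, notably Darboux totally integrable foliations [ABTW] and pull-backs of foliations that can already be resolved [BS]. The general problem has been open from dimension four on [CS, §2].

**Theorem A.** *Let $\mathcal F$ be a foliation by curves on a smooth variety $X$, of any dimension, over a field of characteristic zero. Let $Z\subset X$ be its non-elementary locus. There are a smooth Deligne–Mumford stack $\mathcal X$ and a proper birational morphism $\pi:\mathcal X\to X$ such that:*

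1. *the induced foliation on $\mathcal X$ is everywhere elementary;*
2. *$\pi$ is an isomorphism over $X\setminus Z$, and the coarse space of $\mathcal X$ is projective over $X$;*
3. *$\pi^{-1}(Z)_{\rm red}$ is a simple normal crossings divisor, each component of which is either invariant or everywhere transverse to the foliation.*

A singular variety can first be resolved by Hironaka's theorem. Thus every foliation by curves on a projective variety has a model with the singularities assumed in McQuillan's minimal model theorem [Mc2]. We do not claim that $\pi$ is functorial or that it is a sequence of weighted blow-ups in smooth centres, and we do not treat non-algebraic analytic fields.

One ingredient of the proof also gives the following bound, which is classical for $n=2$ [vdE, Ch. 1].

**Theorem B.** *For all $n,d$ there is $N$ such that every locally nilpotent derivation $D$ of $k[x_1,\dots,x_n]$ with $\deg Dx_i\le d$ satisfies $D^Nx_i=0$ for all $i$.*

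**The method.** Let $\partial$ generate $\mathcal F$, let $F=k(X)$, and put $\delta=T\partial$ on $F[T]$. A finitely generated $\delta$-stable graded algebra $\mathcal A\subset F[T]$ gives a stack with a regular twisted vector field. This field is elementary provided every $hT^m\in\mathcal A$ satisfies
$$v(h)\ge m\,\min_g v(\partial g/g)$$
for all divisorial valuations $v$. This inequality is preserved by $\delta$, so the whole difficulty is finite generation.

Regard $v$ as a non-archimedean initial condition for the flow of $\partial$. The generators of $\mathcal A$ as a differential algebra stay bounded along the trajectory on a disc of some maximal radius. Finite generation follows if boundedly many derivatives detect this radius. We prove this by a uniform zero estimate (§3) and a criterion for analytic continuation (§§4–5), which are combined in §6. Section 7 confines the modification to $Z$, and §8 proves Theorem A.

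Studying radii of convergence on valuation spaces follows Kedlaya's work on linear connections [Ke]. Lemma 2.2 is a form of the Dwork–Robba bounds [DR]. Section 4 is close to Halupczok's non-archimedean stratifications [Ha]. The use of partial derivatives of a differential polynomial in §5 was suggested by [ADH].

**Conventions.** Valuations are trivial on $k$ and may have any rank. In particular, nonzero integers have absolute value $1$. We write valuations additively ($v$) or multiplicatively ($|\cdot|$), and $O,\mathfrak m,\kappa$ denote the valuation ring, its maximal ideal and its residue field. A *divisorial* valuation is a positive multiple of the order along a prime divisor on a normal model; for these, $|\cdot|=e^{-v}$.

Differentials and derivations are over $k$. A derivation acts on forms by $\partial(f\,dg)=\partial f\,dg+f\,d\partial g$. Ultraproducts over a directed set use an ultrafilter containing all tails.

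## 2. Logarithmic forms and bounded modules

Let $F$ be a finitely generated extension of $k$ inside a valued field $K$. Let $\mathcal N(F)\subset\Omega_F\otimes_FK$ be the $O_K$-module generated by all $d\log g=dg/g$ with $g\in F^\times$.

**Lemma 2.1.**

(a) *If $F'\subset K$ is finite over $F$, then $\mathcal N(F')=\mathcal N(F)$.*

(b) *If $q\in F$, $|q|=1$, and the residue of $q$ is transcendental over $k$, then $d\log q\notin\mathfrak m\,\mathcal N(F)$.*

(c) *If the valuation is divisorial on $F$, then $\mathcal N(F)$ is finitely generated.*

*Proof.* We use smooth proper models $V$ of $F$ with simple normal crossings divisors $D$, supplied by Hironaka's theorem. The bundle $\Omega_V(\log D)$ is locally generated by forms $d\log g$. It contains $d\log g$ whenever $g$ is a unit off $D$.

(a) Let $\eta\in F'^\times$. Choose $(V,D)$ so that, over $V\setminus D$, the normalization $V'$ of $V$ in $F'$ is étale and $\eta$ is a unit. Then $d\log\eta$ is a section of the pull-back of $\Omega_V(\log D)$. Indeed, this holds in codimension one by tameness, and $V'$ is normal. Now localize at the centre of the valuation on $V'$.

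(b) Suppose $d\log q=\sum\epsilon_i\,d\log g_i$ with $\epsilon_i\in\mathfrak m$. Choose $(V,D)$ so that the $g_i$ are units off $D$ and $q:V\to\mathbb P^1$ is a morphism. At the centre $p$ of the valuation, $q$ is a unit and $dq$ vanishes in $\Omega_V(\log D)\otimes\kappa(p)$. The kernel of $\Omega_V\otimes\kappa(p)\to\Omega_V(\log D)\otimes\kappa(p)$ is spanned by the differentials of equations of the components of $D$ through $p$. These vanish in $\Omega_{\kappa(p)}$. Hence $d\bar q=0$ there, so $\bar q$ is algebraic over $k$, a contradiction.

(c) If $x$ is a uniformizer of the valuation ring $O_F$, then $\mathcal N(F)$ is generated by $d\log x$ and $\Omega_{O_F}$. ∎

Let $E$ be a field with a derivation $\partial$ and a valuation $v$. Let $\lambda$ lie in an ordered group containing the value group, and suppose
$$v(\partial g)\ge v(g)+\lambda\qquad(g\in E).\tag{1}$$
On $E(T)$ put $\delta=T\partial$, with $\delta T=0$, and
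$$v_\lambda\Big(\sum f_jT^j\Big)=\min_j\big(v(f_j)-j\lambda\big).$$
Then $v_\lambda(\delta g)\ge v_\lambda(g)$ on $E(T)$. Let $O$ be the valuation ring of $v_\lambda$.

A finite-dimensional differential module $M$ over $E$ is *$\lambda$-bounded* if $M\otimes E(T)$ has a $\delta$-stable lattice. Here a lattice is a finitely generated $O$-submodule that spans. Every $\omega\in M$ has a *minimal equation*, the one of least order of the form
$$\partial^m\omega+b_1\partial^{m-1}\omega+\dots+b_m\omega=0,\qquad b_j\in E.$$

**Lemma 2.2.** *$M$ is $\lambda$-bounded if and only if $v(b_j)\ge j\lambda$ in the minimal equation of every $\omega\in M$. Submodules and quotients of $\lambda$-bounded modules are $\lambda$-bounded.*

*Proof.* The inequalities say that $\sum_{j<m}O\delta^j\omega$ is $\delta$-stable. Summing over a basis of $M$ gives a stable lattice.

Conversely, let $\Lambda$ be a stable lattice and $\omega\ne0$. Let $M_j$ be the span of $\omega,\dots,\delta^{j-1}\omega$. Finitely generated torsion-free $O$-modules are free. So there are $e_1,\dots,e_m$ such that $e_1,\dots,e_j$ is a basis of $\Lambda\cap M_j$ for each $j$. Write $\omega=a_0e_1$ and
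$$\delta e_j\in a_je_{j+1}+\sum_{i\le j}Oe_i,\qquad 0\ne a_j\in O\quad(1\le j<m).$$
Put $f_j=a_0\cdots a_{j-1}e_j$ and $f_{m+1}=0$. Logarithmic $\delta$-derivatives lie in $O$, so $\delta f_j\in f_{j+1}+\sum_{i\le j}Of_i$. Thus $\sum Of_j$ is stable and has the basis $\omega,\dots,\delta^{m-1}\omega$. This gives the inequalities.

The lattice condition passes to quotients, and the condition on equations passes to submodules. ∎

Now let $F/k$ be finitely generated, with a derivation $\partial\ne0$. The *standard elements* of $F[T]$ are:

- the elements $\delta g/g=(\partial g/g)T$, for $g\in F^\times$;
- the elements $b_jT^j$ arising from the minimal equations of forms $\omega\in\Omega_F$.

For a divisorial valuation $v$ put
$$c(v)=\min_{g\in F^\times}v(\partial g/g).$$
This is finite by Lemma 2.1(c). We have
$$\partial(d\log g)=(\partial g/g)\;d\log(\partial g/g),\tag{2}$$
where the right side is read as $0$ if $\partial g=0$. Hence $\mathcal N(F)\subset\Omega_F\otimes F(T)$ is a $\delta$-stable lattice for $\lambda=c(v)$. So $\Omega_F$ is $c(v)$-bounded, and Lemma 2.2 gives
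$$v(h)\ge m\,c(v)\quad\text{for every standard element }hT^m\text{ and every divisorial }v.\tag{3}$$

## 3. A uniform zero estimate

Let $K$ be complete for a discrete or trivial absolute value. Call $r>0$ *irrational* if no positive integer power of $r$ lies in $|K^\times|$. For such $r$, let $K_r$ be the ring of series $\sum_{j\in\mathbb Z}c_jt^j$ with $|c_j|r^j\to0$ as $|j|\to\infty$, normed by $\max|c_j|r^j$.

A nonzero $g\in K_r$ has a unique largest term, whose exponent we call $\nu(g)$. Thus $K_r$ is a valued field. For $\theta=t\,d/dt$ we have
$$\theta g/g\equiv\nu(g)\pmod{\mathfrak m},\qquad \theta O\subset\mathfrak m.\tag{4}$$
If $g$ is a power series, $\nu(g)$ is its number of zeros in the disc of radius $r$.

Let $A$ be a localization of a finitely generated $k$-algebra, with a derivation $\partial$. A *trajectory* is a $k$-algebra map $\varphi:A\to K_r$ with $\varphi(\partial f)=\varphi(f)'$. It is *linearly solvable* if the differential module $\Omega_A\otimes_\varphi K_r$ is spanned by horizontal elements. In other words, the variational equation has a full set of solutions.

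**Theorem 3.1.** *For each $f\in A$ there is $N$ such that $|\nu(\varphi(f))|\le N$ for all $K$, all $r$, and all linearly solvable trajectories $\varphi$ with $\varphi(f)\ne0$.*

The model example is $ty'=\mu y$ with parameter $\mu$. The solutions $t^\mu$ have unbounded order, but their derivative in $\mu$ contains $\log t$. We show that unbounded order always forces such a logarithm.

*Proof.* **Step 1.** Let $W\subset K_r$ be a $K$-subspace of dimension $m$. We claim that $W$ is killed by an operator
$$(\theta-b_m)\cdots(\theta-b_1),\qquad b_j\in O\text{ with distinct residues},\tag{5}$$
where moreover the residues lie in $\nu(W\setminus0)$.

Take $0\ne g_1\in W$ and $b_1=\theta g_1/g_1$, so that $(\theta-b_1)g=g_1\theta(g/g_1)$. Subtracting a $K$-multiple of $g_1$ from $g$, we may assume that $g/g_1$ has no constant term. This shows that the nonzero elements of $(\theta-b_1)W$ have $\nu$ in $\nu(W\setminus0)\setminus\{\nu(g_1)\}$. That space has dimension $m-1$, so the claim follows by induction.

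Apply the claim to the coordinates of $\varphi(f)^{-1}df$ in a horizontal basis. This form is then killed by an operator (5), with $m$ at most the number of generators of $\Omega_A$.

**Step 2.** Suppose $\varphi_i$ is a sequence of linearly solvable trajectories for which $N_i=\nu(\varphi_i(f))$ satisfies $|N_i|\to\infty$. Let $K^*$ be the ultraproduct of the target fields, with residue field $\kappa$. Let $F\subset K^*$ be the fraction field of the image of $A$. It is finitely generated over $k$ and stable under $\partial=d/dt$. We identify $f$ with its image.

The class $\mathbf N\in\kappa$ of $(N_i)$ is transcendental over $k$, because a nonzero polynomial has finitely many roots. Since $\Omega_A$ is finitely presented, Step 1 shows that an operator (5) kills $d\log f\in\Omega_F\otimes K^*$.

By (2) and (4), $\theta$ acts $\kappa$-linearly on $\mathcal N(F)/\mathfrak m\mathcal N(F)$. Write $[g]$ for the class of $d\log g$. Then $[f]$ is killed by a polynomial in $\theta$ with distinct roots.

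**Step 3.** Put $f_0=f$ and $f_{j+1}=\partial f_j/f_j$. By (4),
$$tf_1\equiv\mathbf N,\qquad tf_2\equiv tf_3\equiv-1\pmod{\mathfrak m}.$$
For $0\neq\epsilon\in F\cap\mathfrak m$ we have $[1+\epsilon]=0$, since $d\epsilon=\epsilon\,d\log\epsilon$. Hence $[f_3]=[f_2]$, and (2) gives
$$\theta[f]=\mathbf N[f_1],\qquad\theta[f_1]=-[f_2],\qquad\theta[f_2]=-[f_2].$$
Therefore $\theta(\theta+1)[f]=\mathbf N[f_1/f_2]$ and $\theta^2(\theta+1)[f]=0$.

The minimal polynomial of $[f]$ has distinct roots, so $[f_1/f_2]=0$. But $f_1/f_2$ has the transcendental residue $-\mathbf N$. This contradicts Lemma 2.1(b). ∎

*Proof of Theorem B.* Take $\mathbb Q$ as ground field. Let $A=\mathbb Q[a][x]$ carry the universal derivation of degree at most $d$, whose coefficients $a$ are constants. Given $D$, take $K=k(x)$ with the trivial absolute value and $r=2$. Let $\varphi$ send $a$ to the coefficients of $D$, and $x_i$ to $\exp(tD)x_i\in K[t]$. Then $\nu(\varphi(x_i))$ is the degree in $t$.

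Along $\varphi$ we have $\partial(da)=0$ and $\partial(dx)=J\,dx+H\,da$, with $J$ and $H$ matrices over $K[t]$. The Jacobian matrix $U$ of $\exp(tD)$ lies in $GL_n(K[t])$ and satisfies $U'=JU$. So $da$ and $U^{-1}dx-\big(\int U^{-1}H\,dt\big)da$ form a horizontal basis. Apply Theorem 3.1 to each $x_i$. ∎

## 4. A Whitney condition

Let $K$ be an algebraically closed valued field, $a\in K^s$ and $\rho\in K^\times$. For $0\ne Q\in K[x]$, let $c_Q$ be a coefficient of $Q(a+\rho z)$ of largest absolute value. Let $\operatorname{in}Q\in\kappa[z]$ be the reduction of $c_Q^{-1}Q(a+\rho z)$, and put $\operatorname{in}0=0$. Up to nonzero scalars, $\operatorname{in}$ is well defined and multiplicative. For $u\in O^s$, write $\partial_{\bar u}=\sum\bar u_i\,\partial/\partial z_i$.

**Lemma 4.1.** *Let $K_0\subset K$ be finitely generated over $k$. Suppose $\partial_{\bar u}\operatorname{in}Q=0$ for all $Q\in K_0[x]$. For every finite set $G\subset K_0(a)^\times$ there is a $K_0$-derivation $D:K_0(a)\to K$ with*
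$$|Da_i-\rho u_i|<|\rho|\quad(1\le i\le s),\qquad |Dg|<|g|\quad(g\in G).$$

*Proof.* We use induction on $s$, the case $s=0$ being trivial. We may assume $G=\{Q_1(a),\dots,Q_l(a)\}$ with $Q_i\in K_0[x]$. Let $P$ be the product of the $Q_i$. If the $a_i$ are algebraically dependent over $K_0$, include in $P$ a further nonzero factor vanishing at $a$. Put $m=\deg\operatorname{in}P$.

If $m=0$, then $P(a)\ne0$, so the $a_i$ are independent. Set $Da_i=\rho u_i$. Each $\operatorname{in}Q_i$ is constant, so $|DQ_i(a)|<|Q_i(a)|$.

Let $m\ge1$. A change of coordinates in $GL_s(\mathbb Q)$ preserves norms. After such a change, $P$ has constant leading coefficient in $x_s$, and $\operatorname{in}P$ has degree $m$ in $z_s$. Put $Q=\partial^{m-1}P/\partial x_s^{m-1}$ and $a'=(a_1,\dots,a_{s-1})$. Then
$$\operatorname{in}Q=\ell_0+\sum\ell_iz_i,\qquad \ell_s\ne0.$$
So $Q(a',\cdot)$ has a root $\zeta$ with $|\zeta-a_s|\le|\rho|$. Let $\Sigma$ consist of $\zeta$ and the roots of $P(a',\cdot)$. Its elements are algebraic over $K_0(a')$.

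By Lemma 2.1(a), the forms $d\log(\xi-\xi')$, for distinct $\xi,\xi'\in\Sigma$, are $O$-linear combinations of finitely many $d\log g$ with $g\in K_0(a')$. Induction therefore gives a $K_0$-derivation $D$ on $K_0(a',\Sigma)$ with
$$|Da_i-\rho u_i|<|\rho|\quad(i<s),\qquad|D(\xi-\xi')|<|\xi-\xi'|.$$
Differentiate $Q(a',\zeta)=0$, divide by $c_Q$ and reduce. We find that $D\zeta/\rho\in O$ and
$$\sum_{i<s}\ell_i\bar u_i+\ell_s\,\overline{D\zeta/\rho}=0.$$
By hypothesis $\sum_{i\le s}\ell_i\bar u_i=0$. Hence $|D\zeta-\rho u_s|<|\rho|$.

Let $\xi_0\in\Sigma$ be closest to $a_s$, and set $Da_s=D\xi_0$. This is legitimate. If the $a_i$ are dependent, then $a_s=\xi_0$. Otherwise $a_s$ is transcendental over $K_0(a',\Sigma)$.

Since $|\xi_0-\zeta|\le|\rho|$, we get $|Da_s-\rho u_s|<|\rho|$. For $\xi\in\Sigma$ with $\xi\ne a_s$ we have $|\xi_0-\xi|\le|a_s-\xi|$, so
$$|D(a_s-\xi)|=|D(\xi_0-\xi)|<|a_s-\xi|.$$
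Each $Q_i(a)$ is an element of $K_0$ times a product of such differences. ∎

**Proposition 4.2.** *Let $P\in k[T,x_0,\dots,x_n]$, and write $P_j=\partial P/\partial x_j$. There is a finite set $\mathcal Q\subset k[T,x]$, closed under all $\partial/\partial x_j$, with the following property. For all $K,a,\rho$ as above and all $\tau\in K$ satisfying*
$$P(\tau,a)=0,\qquad|P_j(\tau,a)|<|P_n(\tau,a)|\quad(j<n),\tag{6}$$
*the $\kappa$-algebra $S$ generated by the polynomials $\operatorname{in}Q(\tau,\cdot)$, $Q\in\mathcal Q$, contains $z_n$.*

*Proof.* We first find $\mathcal Q$ such that, whenever (6) holds, $\partial_{\bar u}S=0$ implies $\bar u_n=0$. Suppose every finite $\mathcal Q$ has a counterexample, and take their ultraproduct. It satisfies (6), it has $|u_n|=1$, and it satisfies the hypothesis of Lemma 4.1 for $K_0=k(\tau)$. The lemma gives $D$ with $|Da_j|\le|\rho|=|Da_n|$. Together with (6), this contradicts $\sum P_j(\tau,a)Da_j=0$.

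Enlarge $\mathcal Q$ so that it is closed under derivatives. Then $S$ is stable under all $\partial/\partial z_j$. We claim that $S=\kappa[W]$, where $W$ is the space of linear forms in $S$. Otherwise, take $f\in S\setminus\kappa[W]$ of least degree. All its partial derivatives lie in $\kappa[W]$. In coordinates extending a basis of $W$, this shows that $f$ is an element of $\kappa[W]$ plus a linear form. That linear form lies in $S$, hence in $W$, a contradiction.

Thus $z_n$ vanishes on every vector annihilated by $W$, and so $z_n\in W$. ∎

## 5. Analytic continuation

Let $F/k$ be finitely generated, with a derivation $\partial\neq0$. For a divisorial valuation $v$ with completion $K$, consider the Taylor homomorphism
$$\varphi:F\to K[[t]],\qquad\varphi(f)=\sum_j\partial^jf\,\frac{t^j}{j!}.$$
For a power series $g=\sum g_jt^j$ put $|g|_R=\sup|g_j|R^j$. Say that $g$ is *overconvergent at $R$* if $|g|_r<\infty$ for some $r>R$. In that case $r\mapsto|g|_r$ is continuous at $R$.

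Integration from $0$, denoted $I$, multiplies $|\cdot|_R$ by $R$. Since $\varphi(g)=g\exp\big(I\varphi(\partial g/g)\big)$, we have
$$\begin{aligned}|\varphi(\partial g/g)|_R\le R^{-1}&\ \Longrightarrow\ |\varphi(g)|_R\le|g|,\\ |\varphi(\partial g/g)|_R<R^{-1}&\ \Longrightarrow\ |\varphi(g)-g|_R<|g|.\end{aligned}\tag{7}$$

**Proposition 5.1.** *Let $y\in F$ with $\partial y\ne0$, and let $b_1,\dots,b_n$ be the coefficients of the minimal equation of $dy$. There is a finite set $G_y\subset k[y,\dots,\partial^ny]\setminus0$, containing $y$ and a common denominator of the $b_j$, with the following property. If $v$ is divisorial, $R>0$, and*
$$|\varphi(\partial g/g)|_R<R^{-1}\quad(g\in G_y),\qquad|\varphi(b_j)|_R<R^{-j}\quad(1\le j\le n),$$
*then $\varphi(y)$ is overconvergent at $R$.*

*Proof.* The elements $y,\dots,\partial^{n-1}y$ are algebraically independent, and there is an irreducible relation $P(y,\dots,\partial^ny)=0$. Let $S_j\in F$ be the value of $\partial P/\partial x_j$ at $(y,\dots,\partial^ny)$. Then $S_n\ne0$ and $b_j=S_{n-j}/S_n$.

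Apply Proposition 4.2 to $\widetilde P=T^eP(x_0,x_1/T,\dots,x_n/T^n)$, with $e$ large, to obtain $\mathcal Q$. Let $G_y$ consist of $y$, $S_n$, and all nonzero coefficients of the polynomials
$$Q(T,y,T\partial y,\dots,T^n\partial^ny)\in F[T],\qquad Q\in\mathcal Q.$$

Given $v$ and $R$, take a complete algebraically closed extension $K'$ of $K$ with $|K'^\times|=\mathbb R_{>0}$. Choose it to contain an element $\tau$ with $|\sum c_i\tau^i|=\max|c_i|R^i$ for all $c_i\in K$. Put
$$\eta(t)=\varphi(y)(\tau t),\qquad\gamma=(\eta,\eta',\dots,\eta^{(n)}).$$
By (7), $|\gamma|_1<\infty$. By (7) and the choice of $\tau$, for each $Q\in\mathcal Q$ either $Q(\tau,\gamma)=0$ or
$$|Q(\tau,\gamma)-Q(\tau,\gamma(0))|_1<|Q(\tau,\gamma(0))|.\tag{8}$$
Let $p$ be the scalar multiple of $\widetilde P(\tau,\cdot)$ whose partial derivatives $p_j$ satisfy $p_n(\gamma(0))=1$. The hypotheses give
$$p(\gamma)=0,\qquad|p_n(\gamma)-1|_1<1,\qquad|p_j(\gamma)|_1<1\quad(j<n).\tag{9}$$
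Let $\eta_M$ be the truncation of $\eta$ at degree $M>n$, and put $\gamma_M=(\eta_M,\dots,\eta_M^{(n)})$.

**Step 1: the coefficients of $\eta$ tend to zero.** Otherwise the upper limit of their absolute values is $|\rho|$ for some $\rho\in K'^\times$. Every derivative of $\eta$ has the same upper limit.

By (9), Proposition 4.2 applies with $a=\gamma(0)$ and this $\rho$. It gives a polynomial $\Phi$ over $O_{K'}$ with
$$\Phi\Big(\big(c_Q^{-1}Q(\tau,\gamma(0)+\rho z)\big)_Q\Big)\equiv z_n\pmod{\mathfrak m}.$$
Since $\mathcal Q$ is closed under derivatives, (8) and Taylor's formula give
$$\Phi\Big(\big(c_Q^{-1}Q(\tau,\gamma(t)+\rho z)\big)_Q\Big)=z_n+\Theta(t,z).$$
Here $\Theta$ is a polynomial in $z$ whose coefficients are power series of norm $|\cdot|_1<1$.

Substitute $z=(\gamma_M-\gamma)/\rho$. The norm of this vector tends to $1$ as $M\to\infty$, so $|\Theta(t,z)|_1<1$ for large $M$. The left side becomes a polynomial in $t$. Thus the coefficients of $\eta^{(n)}/\rho$ have upper limit less than $1$, a contradiction.

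**Step 2: overconvergence.** By Step 1, $|\gamma-\gamma_M|_1\to0$. Put $w=(\eta-\eta_M)^{(n)}\in tK'[[t]]$, so that $\gamma-\gamma_M=(I^nw,\dots,Iw,w)$. Expanding $p(\gamma)=0$ around $\gamma_M$ shows that $w$ is a fixed point of
$$\Psi(\zeta)=-p_n(\gamma_M)^{-1}\Big(p(\gamma_M)+\sum_{j<n}p_j(\gamma_M)I^{n-j}\zeta+q_M(I^n\zeta,\dots,\zeta)\Big).$$
The polynomial $q_M$ has only terms of degree at least two. Its coefficients lie in $K'[t]$ and have norm less than a constant $C>1$ independent of $M$.

Fix $0<\epsilon<1/C$. By (9), we can choose $M$ so that
$$|p(\gamma_M)|_1<\epsilon,\qquad|p_n(\gamma_M)-1|_1<1,\qquad|p_j(\gamma_M)|_1<1\quad(j<n).$$
All these bounds are strict and concern finitely many polynomials in $t$. So for $r>1$ close to $1$, $\Psi$ preserves the set $\{\zeta\in tK'[[t]]:|\zeta|_r\le\epsilon\}$.

This set is $t$-adically closed, and $\Psi$ is a $t$-adic contraction of $tK'[[t]]$. Its unique fixed point $w$ therefore lies in the set. Hence $|\eta|_r<\infty$. ∎

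## 6. Finite generation

Keep the notation of §5, and fix a finitely generated $k$-algebra $A$ with fraction field $F$. For homogeneous elements put
$$\|hT^m\|_R=R^m|\varphi(h)|_R=\sup_j|\partial^jh|\,R^{m+j}.$$
Thus $\|\beta\|_R\le1$ means that all $\delta^j\beta$ lie in the valuation ring of $v_{\log R}$.

Call $R$ *good* for $v$ if $|\varphi(f)|_R<\infty$ for all $f\in A$, and the resulting trajectory $F\to K_r$ is linearly solvable for every irrational $r<R$. Any radius smaller than a good one is good.

**Lemma 6.1.** *Suppose $|\varphi(f)|_R<\infty$ for all $f\in A$. Suppose also that finitely many forms $\omega_a$ span $\Omega_F$, that $\partial\omega_a=\sum_b\gamma_{ab}\omega_b$, and that $\|\gamma_{ab}T^{1+j_a-j_b}\|_R\le1$ for some integers $j_a$. Then $R$ is good.*

*Proof.* Solve $U'=-U\varphi(\gamma)$, $U(0)=1$, in formal power series. The recursion for the coefficients gives $|U_{ab}|_R\le R^{j_b-j_a}$. So $U$ is an invertible matrix over $K_r$ for $r<R$. The entries of $U\omega$ are horizontal and span. ∎

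**Lemma 6.2.** *Let $A_0\subset F$ be a finitely generated $k$-algebra. Let $H\subset F[T]$ be a finite set of homogeneous elements of positive degree, not all zero. For divisorial $v\ge0$ on $A_0$, let $R(v)$ be the largest $R$ with $\|\beta\|_R\le1$ for all $\beta\in H$. Suppose that for every such $v$:*

(i) *$R(v)$ is good;*

(ii) *if $\|\beta\|_{R(v)}<1$ for all $\beta\in H$, then $\varphi(h)$ is overconvergent at $R(v)$ for all $hT^m\in H$.*

*Then $\mathcal B=A_0[\delta^jH:j\ge0]$ is finitely generated.*

*Proof.* We have $0<R(v)<\infty$, because $c(v)$ is finite and $H$ has a nonzero element. By (i) and Theorem 3.1, there is $N$, independent of $v$, such that $\nu(\varphi(h))\le N$ for all nonzero $hT^m\in H$ and all irrational $r<R(v)$. Letting $r\to R(v)$ gives
$$\|hT^m\|_{R(v)}=\max_{j\le N}|\partial^jh|\,R(v)^{m+j}.$$
By (ii) and the maximality of $R(v)$, one of these norms equals $1$.

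List the nonzero elements $\delta^j\beta$ with $\beta\in H$ and $j\le N$ as $h_iT^{m_i}$. We have shown that $\log R(v)=\min_iv(h_i)/m_i$. Consequently every $fT^d\in\mathcal B$ satisfies
$$v(f)\ge d\,\min_iv(h_i)/m_i\quad\text{for all divisorial }v\ge0\text{ on }A_0.\tag{10}$$

Let $m$ be a common multiple of the $m_i$. Take a normal model $Y$ of $F$, proper over $\operatorname{Spec}A_0$, on which the $h_i^{m/m_i}$ generate an invertible sheaf $\mathcal M$. By (10), $f^m\in H^0(Y,\mathcal M^d)$. The section ring of $\mathcal M$ is finite over the subalgebra generated by these generating sections. Hence $fT^d$ is integral over $\mathcal B_N=A_0[h_iT^{m_i}]$.

The integral closure of $\mathcal B_N$ in the finitely generated field $F(T)$ is a finite $\mathcal B_N$-module. So its submodule $\mathcal B$ is also finite. ∎

**Theorem 6.3.** *Let $A$ be a finitely generated $k$-domain with a derivation $\partial$, and let $G_0\subset A\setminus0$ be finite. There are a finite set $G$ with $G_0\subset G\subset A\setminus0$, with product $g$, and a finite set $H\subset A[1/g][T]$ of standard elements, such that $H$ contains $\delta f/f$ for all $f\in G$ and $k[\delta^jH:j\ge0]$ is finitely generated.*

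*Proof.* If $\partial=0$, take $G=G_0$ and $H=\{0\}$. Otherwise, let $Y\supset G_0$ be a finite set of nonzero generators of $A$. Let $G$ be the union of $Y$ and the sets $G_y$ for $y\in Y$ with $\partial y\ne0$. Let $H$ consist of the $\delta f/f$ for $f\in G$, and the elements $b_jT^j$ from the minimal equations of the $dy$, $y\in Y$.

We check Lemma 6.2 with $A_0=k$ and $R=R(v)$. By (7), $|\varphi(y)|_R<\infty$ for $y\in Y$. Apply Lemma 6.1 to the forms $\partial^jdy$, with weight $j$, for $j$ less than the order of the minimal equation of $dy$. This gives (i).

Now suppose all the norms are less than $1$. By Proposition 5.1, every element of $\varphi(A)$ is overconvergent at $R$. For $f\in G$, the strict inequality in (7) persists at a slightly larger radius, so $1/\varphi(f)$ is overconvergent too. Since $H\subset A[1/g][T]$, this gives (ii). ∎

## 7. Confining the modification to $Z$

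Return to $(X,\mathcal F)$, with $n=\dim X$ and $F=k(X)$. Let $\mathcal L$ be the dual of $T_{\mathcal F}$. A *chart* is an affine open set $\operatorname{Spec}A$ on which $T_{\mathcal F}$ has a generator $\partial$ and $\Omega_A$ has a basis $e_1,\dots,e_n$. We identify $T$ with the generator of $\mathcal L$ dual to $\partial$. Then $hT^m$ is a rational section of $\mathcal L^m$.

From now on, for divisorial $v$ centred on $X$, we compute $c(v)$ in a chart containing the centre. The choice of chart does not matter.

Let $\mathfrak j$ be the ideal generated by $\partial A$. Let $C$ be the $A$-linear endomorphism of $\Omega_A$ with $Ce_i=\partial e_i$, and write its characteristic polynomial as $x^n+\chi_1x^{n-1}+\dots+\chi_n$. Modulo $\mathfrak j$, the action of $\partial$ on $\Omega_A$ is linear and equals $C$. Multiplying $\partial$ by a unit multiplies this action by the same unit. Hence
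$$\mathfrak j,\qquad\mathfrak z=\mathfrak j+(\text{entries of }C^n),\qquad\mathfrak c_d=\mathfrak j+(\chi_d)$$
are globally defined ideal sheaves, and $V(\mathfrak z)=Z$.

**Lemma 7.1.** *Let $v$ be divisorial and centred on $X$, and put $c=c(v)$. Then $v(\mathfrak z)\ge c$. If $v(\mathfrak j)\ge nc$, then $v(\mathfrak c_d)\ge dc$ for $1\le d\le n$.*

*Proof.* We may assume $c>0$. Let $O$ be the valuation ring of $v_c$ on $F(T)$. Put $\Lambda_0=\sum_iOe_i$ and $\Lambda=\sum_i\sum_{j<n}O\delta^je_i$. By (3), $\Lambda$ is $\delta$-stable. Thus $\delta^ne_i\in\Lambda\subset T^{n-1}\Lambda_0$, so the coordinates of $\partial^ne_i$ have valuation at least $c$. Also $v(\mathfrak j)\ge c$, and $\partial^je_i\equiv C^je_i$ modulo $\mathfrak j$. Hence $v(\mathfrak z)\ge c$.

If $v(\mathfrak j)\ge nc$, then $\delta^je_i-(TC)^je_i\in\Lambda_0$ for $j\le n$. So $\Lambda$ is spanned by the $(TC)^je_i$ with $j<n$, and it is preserved by $TC$. Therefore $\chi_dT^d\in O$. ∎

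A *majorant* is a function of the form
$$\psi(v)=\big(v(\mathfrak a_1)-v(\mathfrak a_2)\big)/m,$$
where $m\ge1$ and the ideal sheaves $\mathfrak a_i$ contain powers of $\mathfrak z$, such that $\psi(v)\ge c(v)$ for all divisorial $v$ centred on $X$. Functions of this form are closed under sums, rational multiples and minima. So the majorants form a downward directed set.

**Lemma 7.2.** *The following functions are majorants.*

(a) $v(\mathfrak z)$.

(b) *$\big(v(\mathfrak a+\mathfrak z^{N+m})-v(\mathfrak b+\mathfrak z^N)\big)/m$, for any $N\ge0$. Here $hT^m\ne0$ is a standard element for the derivation of some chart, and $\mathfrak a,\mathfrak b$ are its ideals of zeros and poles on $X$ as a section of $\mathcal L^m$.*

(c) *$v(\mathfrak c_d+\mathfrak z^d)/d+\big[(n+1)v(\mathfrak z)-v(\mathfrak j+\mathfrak z^{n+1})\big]$, for $1\le d\le n$.*

*Proof.* Part (a) is Lemma 7.1.

For (b), suppose the chart's derivation is $q$ times a generator at the centre of $v$. Passing to that generator subtracts $m\,v(q)$ from both sides of (3). So $v(\mathfrak a)-v(\mathfrak b)\ge mc(v)$ on all of $X$. The numerator in (b) is at least $\min\big(v(\mathfrak a)-v(\mathfrak b),\,mv(\mathfrak z)\big)\ge mc(v)$.

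In (c) both summands are nonnegative. If $v(\mathfrak j)\ge nc(v)$, the first is at least $c(v)$. Otherwise $v(\mathfrak j)<nv(\mathfrak z)$, and the second is at least $v(\mathfrak z)\ge c(v)$. ∎

**Proposition 7.3.** *For each chart $(A,\partial)$ there is a majorant $\psi$ such that $e^{\psi(v)}$ is good for every divisorial $v\ge0$ on $A$.*

*Proof.* Suppose not. For every majorant $\psi$, choose $v_\psi$ for which $e^{\psi(v_\psi)}$ is not good. The radius $1$ is always good, by Lemma 6.1. So $\psi(v_\psi)>0$.

Take the ultraproduct over all majorants. We obtain a valuation $v$ of $F$, nonnegative on $A$, with values in an ultrapower of $\mathbb R$. Let $\lambda$ be the class of $(\psi(v_\psi))$. Then
$$0<\lambda\le\psi(v)\quad\text{for every majorant }\psi.\tag{11}$$
In particular $\lambda\le v(\mathfrak z)$. Call $hT^d$ *bounded* if $v(h)\ge d\lambda$. We shall build a $\delta$-stable algebra with finitely many bounded generators and transfer it back to the $v_\psi$.

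Consider the prime ideal
$$\mathfrak p=\{f\in A:\ v(f)>Nv(\mathfrak z)\text{ for all }N\in\mathbb N\}.$$
The valuation $v$ induces a valuation on $E=\operatorname{Frac}(A/\mathfrak p)$. Every homogeneous element of $\mathfrak pA_{\mathfrak p}[T^{\pm1}]$ is bounded. Boundedness of a homogeneous element of $A_{\mathfrak p}[T^{\pm1}]$ depends only on its image in $E[T^{\pm1}]$.

**Step 1: standard elements in $A_{\mathfrak p}[T]$ are bounded.** In the notation of Lemma 7.2(b), regularity at $\mathfrak p$ gives $v(\mathfrak b)\le Nv(\mathfrak z)$ for some $N$. For this $N$, (11) gives $m\lambda\le v(\mathfrak a)-v(\mathfrak b)=v(h)$.

In particular, $v(\partial g)\ge v(g)+\lambda$ for $g\in A\setminus\mathfrak p$. Choose $a\in A$ with $v(a)=v(\mathfrak z)$. For $f\in\mathfrak p$, apply this inequality to $a^N$ and to $a^N+f$. We get $v(\partial f)>Nv(\mathfrak z)$ for all $N$. So $\partial\mathfrak p\subset\mathfrak p$, and the induced derivation of $E$ satisfies (1).

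**Step 2: $M=\Omega_A\otimes E$ is $\lambda$-bounded.** Suppose first that $\partial\ne0$ on $E$. By the cyclic vector theorem [De, II.1.3], $M$ has a basis of the form $\omega,\partial\omega,\dots,\partial^{n-1}\omega$. Lift $\omega$ to $\Omega_{A_{\mathfrak p}}$. By Nakayama's lemma, the minimal equation of the lift has order $n$ and coefficients in $A_{\mathfrak p}$. By Step 1, the $\delta^j\omega$ with $j<n$ span a stable lattice.

Suppose instead that $\partial=0$ on $E$. Then $\mathfrak j\subset\mathfrak p$, and $\delta$ acts on $M\otimes E(T)$ as $TC$. The bracket in Lemma 7.2(c) vanishes at $v$, so (11) shows that every $\chi_dT^d$ is bounded. By Cayley–Hamilton, the $(TC)^je_i$ with $j<n$ span a stable lattice.

The exact sequence of differential modules
$$0\to\mathfrak pA_{\mathfrak p}/\mathfrak p^2A_{\mathfrak p}\to M\to\Omega_E\to0$$
and Lemma 2.2 show that both outer terms are $\lambda$-bounded as well.

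**Step 3: an algebra that is stable modulo $\mathfrak p$.** Let $z_i$ generate $\mathfrak p$. Form the column vectors
$$z=(\delta^jz_i)_{i,\,j<n},\qquad\varepsilon=(\delta^je_i)_{i,\,j<n}.$$
Take the minimal equations of the classes of the $z_i$ and $e_i$ in the modules above, and differentiate them until they have order $n$. By Lemma 2.2 and (1),
$$\delta z\equiv\Gamma z\pmod{\mathfrak p^2A_{\mathfrak p}[T]},\qquad\delta\varepsilon=\Gamma'\varepsilon.\tag{12}$$
These relations are homogeneous in $T$, and the entries of $\Gamma,\Gamma'$ are bounded homogeneous elements of $A_{\mathfrak p}[T]$. In the second relation, the error terms in $\mathfrak p\Omega_{A_{\mathfrak p}}T^n$ have been absorbed into $\Gamma'$. Choose $g_0\in A\setminus\mathfrak p$ so that (12) holds over $A[1/g_0]$.

Apply Theorem 6.3 to $A/\mathfrak p$. Let $G_0$ contain the image of $g_0$, the nonzero images of a set of generators of $A$, and numerators and denominators for the nonzero images of the entries of $\Gamma,\Gamma'$. We obtain sets $G$ and $H$. Lift the product of $G$ to an element $g\in g_0A$, and put $S=A[1/g][T^{\pm1}]$. Let $B\subset S$ be generated by:

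- the chosen generators of $A$, together with $T^{-1}$ and $\delta g/g$;
- the entries of $\Gamma$ and $\Gamma'$;
- homogeneous lifts of finitely many homogeneous generators of $k[\delta^jH:j\ge0]$.

All these generators are bounded. For the last group, this follows from (1) on $E$ and the $\lambda$-boundedness of $\Omega_E$.

The image of $B$ in $S/\mathfrak pS$ is generated by $k[\delta^jH]$ and Laurent monomials in $T$ and the elements of $G$. It is $\delta$-stable, because $H$ contains $\delta f/f$ for every $f\in G$. Hence $\delta B\subset B+\mathfrak pS$.

**Step 4: rescaling the normal directions.** Put $s=g/T\in B$. Then $B[1/s]=S$ and $\delta s/s=\delta g/g\in B$. The entries $z_a$ of $z$ generate $\mathfrak pS$.

Put $z'=z/s^l$. For large $l$, the derivatives of the generators of $B$ lie in $B+\sum Bz'_a$. Also, for large $l$, the entries of $\delta z-\Gamma z$ lie in $s^{-l}\sum Bz_az_b$. It follows that
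$$\delta z'-(\Gamma-l\,\delta g/g)z'\quad\text{has entries in}\quad\sum Bz'_az'_b.$$
Thus $B'=B[z']$ is $\delta$-stable. The $z'_a$ are homogeneous and lie in $\mathfrak pS$, so they are bounded.

So $B'$ has finitely many bounded homogeneous generators. For almost all $\psi$, it therefore lies in the valuation ring of $(v_\psi)_{\log R}$, where $R=e^{\psi(v_\psi)}$. As $B'$ is $\delta$-stable, its homogeneous elements have $\|\cdot\|_R\le1$ with respect to $v_\psi$. It contains $A$ and the entries of $\Gamma'$. By Lemma 6.1, $R$ is good for $v_\psi$, a contradiction. ∎

## 8. Proof of Theorem A

We use the following form of resolution of singularities [Te, Theorem 1.1.11].

> Let $W$ be a quasi-excellent noetherian scheme over $\mathbb Q$ and $D\subset W$ a closed subscheme. There is a sequence of blow-ups $W'\to W$, supported over $D\cup W_{\rm sing}$, such that $W'$ is regular and the pull-back of $D$ has simple normal crossings support. The sequence is functorial for regular morphisms.

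**The algebra.** Cover $X$ by finitely many charts. Let $\psi=(v(\mathfrak a_1)-v(\mathfrak a_2))/m$ be the minimum of the majorants given by Proposition 7.3. Multiplying both ideals by $\mathfrak z$, we may assume $V(\mathfrak a_i)=Z$.

Let $X_1$ be the blow-up of $\mathfrak a_1\mathfrak a_2$. Over a chart, $X_1$ is covered by the spectra of the rings
$$A_0=A[\mathfrak a_1\mathfrak a_2/b],\qquad b=a_1a_2,\quad0\ne a_i\in\mathfrak a_i,$$
and $\mathfrak a_iA_0=a_iA_0$. Let $\mathcal A\subset F[T]$ be the smallest $\delta$-stable algebra containing
$$A_0,\qquad\mathfrak zT,\qquad\delta b/b,\qquad(a_1/a_2)T^m.$$

This construction commutes with localization of $A_0$. It does not change if the $a_i$ are multiplied by units. Replacing $\partial$ by $u\partial$, with $u$ a unit, replaces $T$ by $T/u$. It changes $\delta$ in degree $d$ by $d\,\delta u/u$, which lies in $\mathcal A$. So these algebras glue to a sheaf of graded algebras $\mathcal A$ on $X_1$. Over $X\setminus Z$ it equals $\bigoplus_{d\ge0}\mathcal L^d$.

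For every divisorial $v\ge0$ on $A_0$, we have
$$v(h)\ge d\,c(v)\qquad(hT^d\in\mathcal A).\tag{13}$$
Indeed, this holds for the listed generators, because $v(\mathfrak z)$ and $\psi$ are majorants, and it is preserved by $\delta$.

**Finite generation.** Apply Lemma 6.2. Let $H$ consist of the $\delta f$ for generators $f$ of $A_0$, the $zT$ for generators $z$ of $\mathfrak z$, and the two elements $\delta b/b$ and $(a_1/a_2)T^m$. The last element forces $R(v)\le e^{\psi(v)}$, which gives (i).

If all the norms at $R(v)$ are less than $1$, then $R(v)<e^{\psi(v)}$. Since $e^{\psi(v)}$ is good, every element of $\varphi(A)$ is overconvergent at $R(v)$. By (7), so is $1/\varphi(b)$. As $H\subset A[1/b][T]$, this gives (ii). Hence $\mathcal A$ is finitely generated.

**The stack.** Let $W$ be the complement in $\operatorname{Spec}_{X_1}\mathcal A$ of the zero locus of $\mathcal A_{>0}$. The quotient $[W/\mathbb G_m]$ is a Deligne–Mumford stack, proper over $X$, with coarse space $\operatorname{Proj}\mathcal A$. It is isomorphic to $X$ over $X\setminus Z$.

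Apply the quoted theorem to $W$ and the subscheme defined by $\mathfrak a_1\mathfrak a_2$. By functoriality, $W'\to W$ is a sequence of blow-ups in $\mathbb G_m$-invariant centres. Put
$$\mathcal X=[W'/\mathbb G_m].$$
This stack is smooth, and proper and birational over $X$. It satisfies assertion 2 and the normal crossings part of assertion 3.

**The vector field lifts.** Let $\operatorname{Spec}B\subset W$ be an affine open set over $\operatorname{Spec}A_0$. The ring $B[[t]]$ is excellent, and $B\to B[[t]]$ is regular. The automorphism $\exp(t\delta)$ of $B[[t]]$ preserves the ideal $(b)$, because $\delta b\in bB$. By functoriality it lifts to $W'\times_W\operatorname{Spec}B[[t]]$. Modulo $t$ the lift is the identity, by birationality. Its reduction modulo $t^2$ therefore shows that $\delta$ is regular on $W'$ over this chart.

For $0\ne hT^d\in\mathcal A$ with $d>0$, let $V\subset W'$ be the hypersurface $hT^d=1$. These smooth schemes form an étale cover of $\mathcal X$. The map $\mathbb G_m\times V\to W'$ is étale, and the coordinate $s$ on $\mathbb G_m$ satisfies $s^d=hT^d$. The derivation $s^{-1}\delta$ has degree zero, so it induces a regular vector field $\xi$ on $V$. On each component of $V$,
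$$\xi=u^{-1}\partial,\qquad u=s/T,\qquad u^d=h.$$

**The field $\xi$ is elementary.** Suppose $\xi$ vanishes at a closed point $x\in V$ and has nilpotent linear part there. Choose regular parameters $x_1,\dots,x_n$ with
$$\xi x_i\in(x_{i+1},\dots,x_n)+\mathfrak m_x^2.$$
Let $v'$ be the monomial valuation with $v'(x_i)=n+i$. Then $v'(\xi x_i)\ge v'(x_i)+1$. Writing $\xi=\sum(\xi x_i/x_i)\,x_i\,\partial/\partial x_i$, we get $v'(\xi g)\ge v'(g)+1$ for every rational function $g$.

The restriction $v$ of $v'$ to $F$ is divisorial and nonnegative on $A_0$. It satisfies
$$c(v)\ge v'(u)+1>v(h)/d.$$
This contradicts (13).

**The foliation and the boundary.** Near a closed point $x\in V$, write $\xi=f\xi_0$, where $\xi_0$ generates the saturated foliation. If $f(x)\ne0$, then $\xi_0$ is elementary at $x$.

If $f(x)=0$, the linear part of $\xi$ is $g\mapsto(\xi_0g)(x)\,f$ on $\mathfrak m_x/\mathfrak m_x^2$. It is not nilpotent, so $(\xi_0f)(x)\ne0$. Thus $\xi_0$ is nonsingular at $x$ and transverse to the smooth divisor $f=0$. This proves assertion 1.

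Finally, $\xi b\in(b)$, so every component of $\pi^{-1}(Z)_{\rm red}$ is $\xi$-invariant. If $\xi$ does not vanish identically on a component, that component is invariant under the foliation. If it does, the preceding paragraph shows that the component is everywhere transverse. This proves assertion 3. ∎
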